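\documentclass[reqno]{amsart}
\usepackage{amssymb,amsthm}

\newcommand\bC{{\mathbb C}}
\newcommand\bH{{\mathbb H}}
\newcommand\bN{{\mathbb N}}
\newcommand\bQ{{\mathbb Q}}
\newcommand\bR{{\mathbb R}}
\newcommand\bZ{{\mathbb Z}}
\newcommand\cB{{\mathcal B}}
\newcommand\cH{{\mathcal H}}
\newcommand\cK{{\mathcal K}}
\newcommand\cO{{\mathcal O}}
\newcommand\cR{{\mathcal R}}
\newcommand\cT{{\mathcal T}}
\newcommand\al{\alpha}
\newcommand\om{\omega}
\newcommand\wti[1]{\widetilde{#1}}
\newcommand\Ind{\operatorname{Ind}}
\newcommand\End{\operatorname{End}}
\newcommand\Supp{\operatorname{Supp}}
\newcommand\tr{\operatorname{tr}}
\newcommand\gr{\operatorname{gr}}

\newtheorem{proposition}{Proposition}[subsection]
\newtheorem{corollary}[proposition]{Corollary}
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{theorem}[proposition]{Theorem}
\theoremstyle{definition}
\newtheorem{definition}[proposition]{Definition}
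\newtheorem{remark}[proposition]{Remark}
\numberwithin{equation}{subsection}

\begin{document}

\title[Hodge--Riemann relations for Hecke algebras]{Hodge--Riemann relations and Kazhdan--Lusztig theory for affine Hecke algebras with arbitrary parameters}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove, without geometry, Hodge--Riemann relations for a family of algebras attached to finite reflection groups. They yield a Kazhdan--Lusztig algorithm for the irreducible characters of affine Hecke algebras with arbitrary complex parameters, and of graded Hecke algebras of all finite reflection groups with nonzero real parameters. In the graded case they also determine the Jantzen filtration and its signatures.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

The subject of this paper is the Kazhdan--Lusztig theory of affine Hecke algebras, and of their graded versions, for arbitrary values of the parameters. We derive it from the signatures of the $\bullet$-invariant hermitian forms studied by Barbasch and Ciubotaru \cite{BC}.

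\subsection{}
A unitarity algorithm on the model of \cite{ALTV} needs the composition factors of a standard module, their positions in the Jantzen filtration, and the signs of the forms on them. For graded Hecke algebras of geometric type, the first are given by Lusztig \cite{L2,L3}. The other two are the subject of \cite[Conjectures 6.2.2 and 6.3.2]{BC}. We determine all three without any geometric hypothesis.

\begin{theorem}\label{t:A}
Let $\bH$ be the graded affine Hecke algebra of any finite reflection group, with any nonzero real parameters, and fix a real central character. There are polynomials $c_{L,L'}(v)\in\delta_{L,L'}+v\bN[v]$ indexed by pairs of simple modules, integers $d(L)$, and $\bullet$-invariant forms on the simple modules, with the following properties. Consider the Jantzen filtration, in any dominant direction, of the standard module with Langlands quotient $L$.
\begin{enumerate}
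\item Its layers are semisimple.
\item The multiplicity of $L'$ in the $n$-th layer is the coefficient of $v^n$ in $c_{L,L'}(v)$.
\item The form on that multiplicity space is definite, of sign $(-1)^{(n+d(L)-d(L'))/2}$.
\end{enumerate}
The list of simple modules, their weight multiplicities, and the $c_{L,L'}(v)$ are computed from the root system by the Kazhdan--Lusztig algorithm of section \ref{s:alg}.
\end{theorem}

The character theory does not require the Hecke algebra itself to have a hermitian structure.

\begin{theorem}\label{t:B}
Let $H$ be an affine Hecke algebra on the weight lattice, with arbitrary parameters $q_\al\in\bC^\times$. They may be unequal, and they may be roots of unity. At every central character, the same algorithm enumerates the simple $H$-modules and computes their weight multiplicities.
\end{theorem}

We also obtain a unitarity criterion, Corollary \ref{c:unitary}. We do not obtain a list of the unitary modules, and the algorithm computes weights rather than $W$-types.

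\subsection{}
Both theorems come from Theorem \ref{t:HR}. It concerns a graded algebra $\cH$ attached to a finite reflection group $W$ and a $W$-stable set of vectors $\Psi$. When $\Psi$ is the set of weights of a representation of a reductive group, such algebras arise as Ext algebras of sheaves of Springer type \cite{Sa,We}. Theorem \ref{t:HR} gives the analogues of the decomposition theorem and of the local Hodge--Riemann relations for every $W$ and $\Psi$.

The proof deforms a principal series from infinity, where its signature is visible. We show that a certain product of Gram determinants is log-concave on each chamber, and that the Hecke relations bound its derivative at the origin. This prevents it from vanishing during the deformation. The same estimate lets us pass to singular central characters.

\subsection{}
The known approaches to these questions are geometric. For equal and geometric parameters they are in \cite{KL,CG,L2}, and the theory relevant to roots of unity is in \cite{LY}. For unequal parameters, geometric realizations are due to Kato \cite{Ka} and Varagnolo--Vasserot \cite{VV} in classical types, and to Antor \cite{A1,A2} in types $G_2$ and $F_4$. Dihedral groups were treated directly in \cite{KR}. No realization is known for $H_3$ or $H_4$. The Jantzen conjecture was proved in type $A$ by Suzuki \cite{Su}, see also \cite{FH}, and for equal parameters by Ciubotaru \cite{Ci}. Our algorithm follows the plan of Lusztig's \cite{L3}, whose correctness was proved by geometry.

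Several ideas are borrowed. The definition of $\cH$ is in the style of \cite{GKV}. Deformation to infinity is used in \cite{BC}, and wall crossing for Hodge--Riemann relations goes back to McMullen \cite{Mc}. That an invariant form should polarize a filtration is the idea of Schmid and Vilonen \cite{SV}, developed for real groups in \cite{DV}. The calculations of section \ref{s:pol} are elementary versions of the curvature and semisimplicity arguments for variations of Hodge structure \cite{Sc}. The model for Hodge theory without a variety is the work of Elias and Williamson \cite{EW,Wi}, although we use neither their results nor their induction.

\section{Preliminaries: the algebras $\cH$}

\subsection{Definition and basis}
Let $E$ be a Euclidean space, identified with its dual, and let $W$ be a finite reflection group on $E$ with reduced root system $R\supset R^+$. Let $\Psi\subset E\setminus\{0\}$ be a finite $W$-stable set such that no two vectors of $R^+\sqcup\Psi$ are proportional. A \emph{chamber} is a connected component of the complement of the hyperplanes $\beta^\perp$, $\beta\in\Psi$, in the open dominant cone.

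Let $S=\bC[E]$, graded by degree, and let $Q$ be its fraction field. Put $\partial_\al=\al^{-1}(1-s_\al)$. The elements of $Q\rtimes W$ which preserve $S$ form the nil Hecke algebra $\End_{S^W}(S)$. It has an $S$-basis consisting of the products $\partial_w$ taken along reduced words.

\begin{definition}
For chambers $C,D$, let $\cH(C,D)$ be the set of $f=\sum_wf_ww$ in the nil Hecke algebra such that $f_w$ vanishes on $\beta^\perp$ whenever $\beta\in\Psi$ and $\beta(wD)>0>\beta(C)$. Set
$$\cH=\cH(E,W,\Psi)=\bigoplus_{C,D}\cH(C,D).$$
\end{definition}

This is a graded algebra under matrix multiplication. Indeed, let $f\in\cH(C,C')$, $g\in\cH(C',D)$ and $\beta(xyD)>0>\beta(C)$. Then $f_x$ or $x(g_y)$ vanishes on $\beta^\perp$, according to the sign of $\beta(xC')$. We write modules as $M=\bigoplus_CM_C$.

The algebra $\cH(C,C)$ contains $S$, and it contains $\partial_\al$ if $\al^\perp$ is a wall of $C$. If $C_+$ and $C_-$ share a wall $\beta^\perp$, with $\beta(C_+)>0$, we have the two \emph{crossings}
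\begin{equation}\label{e:cross}
u=1\in\cH(C_+,C_-),\qquad u^\bullet=-\beta\in\cH(C_-,C_+).
\end{equation}

\begin{lemma}\label{l:basis}
For every $w\in W$ there is a product $\psi_w=\sum_{y\le w}f_yy\in\cH(C,D)$ of crossings and operators $\partial_\al$ such that
\begin{equation}\label{e:lead}
f_w=\pm\prod_{\beta(wD)>0>\beta(C)}\beta\ \Big/\prod_{\al>0,\ w^{-1}\al<0}\al .
\end{equation}
Any family in $\cH(C,D)$ with these support conditions and leading coefficients is a left and a right $S$-basis.
\end{lemma}

\begin{proof}
Take a generic segment from $wD$ to $C$ and fold it into the dominant cone. Multiply the crossings and the operators $\partial_\al$ for the walls that it meets. The segment meets each separating hyperplane once, which gives (\ref{e:lead}).

Let $f\in\cH(C,D)$ and let $w$ be maximal in its support. The expansion of $f$ in the $\partial_y$, together with the vanishing conditions, shows that $f_w$ is a polynomial multiple of (\ref{e:lead}). Subtract a multiple of $\psi_w$ and repeat.
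\end{proof}

\subsection{Star operation and simple modules}\label{s:star}
Put
$$\mu_C=\Big(\prod_{\al>0}\al\prod_{\beta(C)<0}(-\beta)\Big)^{-1},\qquad m_C=\deg\mu_C .$$
For $f\in\cH(C,D)$ define $f^\bullet=\mu_D^{-1}\big(\sum_ww^{-1}\overline{f_w}\big)\mu_C$. This fixes real polynomials and the $\partial_\al$, and agrees with (\ref{e:cross}). Hence it is a conjugate-linear anti-involution of $\cH$. A \emph{form} on a module will mean a nondegenerate $\bullet$-invariant hermitian form.

The \emph{level} of a homogeneous $f\in\cH(C,D)$ is $2\deg f+m_C-m_D$. Crossings have level $1$, the $\partial_\al$ have level $-2$, and $\bullet$ preserves levels. In a graded module, the degree $p$ part of $M_C$ has level $2p+m_C$.

By a \emph{simple} $\cH$-module we mean a graded simple module, up to shift. These are the simple modules of the finite dimensional graded algebra $\cH/S^W_+\cH$. Let $J$ be their common annihilator. By lifting homogeneous matrix units, choose a graded subalgebra $\bigoplus_L\End(L)$ complementary to $J$ and containing the identity of each $\cH(C,C)$. For each $L$, fix a chamber $C$ and a homogeneous rank one idempotent $e_L\in\End(L_C)$. Grade $L$ so that $e_LL=\bC\ell_L$ has degree $0$. Every module then decomposes, as a vector space, as
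\begin{equation}\label{e:isotypic}
M=\bigoplus_LL\otimes e_LM .
\end{equation}

Suppose that $L$ has a form. It is unique up to a real scalar, and it pairs the levels $d(L)+j$ and $d(L)-j$ for some integer $d(L)$. Choose $\kappa_L\in e_L^\bullet\cH e_L$, of degree $d(L)-m_C$, with $\langle\kappa_L\ell_L,\ell_L\rangle=1$. By averaging we may assume that $\kappa_L^\bullet=\kappa_L$. It maps $e_LM$ bijectively onto $e_L^\bullet M$, since it is invertible modulo $J$. If $M$ has a form, put
\begin{equation}\label{e:multform}
(y,y')_L=\langle\kappa_Ly,y'\rangle,\qquad y,y'\in e_LM .
\end{equation}
When $JM=0$, the form on $L\otimes e_LM$ is the tensor product of the form on $L$ with $(~,~)_L$.

\subsection{Localization}
Let $z\in E$ be dominant. Put $\Psi_z=\Psi\cap z^\perp$ and $\cH_z=\cH(E,W_z,\Psi_z)$. The chambers of $\cH_z$ correspond to the chambers of $\cH$ \emph{adjacent} to $z$, that is, with $z$ in their closure. This gives an inclusion $\cH_z\subset\cH$.

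Let $W^z$ be the set of minimal representatives of $W/W_z$. For $w\in W^z$, the set $w^{-1}C$ lies in one chamber $C_w$ of $\cH_z$. Write $\phi_w$ for $\psi_w\in\cH(C,C_w)$. The sign of $\beta$ on $wC_w$ is that of $\beta(wz)$ if this is nonzero, and that of $\beta(C)$ otherwise. So the leading coefficient of $\phi_w$ is a unit at $wz$.

For $f\in Q\rtimes W$ and $w'\in W^z$, write $fw'=\sum_{w\in W^z}wf^{w,w'}$ with $f^{w,w'}\in Q\rtimes W_z$. Let $\cO$ be the local ring of $S^{W_z}$ at $z$. The next lemma is a form of Lusztig's reduction \cite{L1}.

\begin{lemma}\label{l:loc}\
\begin{enumerate}
\item If $D$ is adjacent to $z$, then $\cH(C,D)=\bigoplus_{w\in W^z}\phi_w\cH_z(C_w,D)$.
\item The map $f\mapsto(f^{w,w'})$ induces isomorphisms, compatible with products,
$$\cO\otimes_{S^W}\cH(C,D)\cong\bigoplus_{w,w'\in W^z}\cO\otimes_{S^{W_z}}\cH_z(C_w,D_{w'}).$$
\end{enumerate}
\end{lemma}

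\begin{proof}
For $y\in W_z$, the product $\phi_w\psi_y$ has the shape required of $\psi_{wy}$. This proves (1).

For (2), we first check on generators that the entries lie in the right side. This is clear for polynomials and crossings. For $\partial_\al$, put $\gamma=w'^{-1}\al$. If $\gamma(z)=0$, the column $w'$ has the single entry $\partial_\gamma$. Otherwise it has two entries $\gamma^{-1}$, in the rows $w'$ and $s_\al w'$, and $C_{w'}=C_{s_\al w'}$.

The points $wz$ are distinct. By the Chinese remainder theorem and Nakayama's lemma, the image of $\cO\otimes S$ consists of all diagonal matrices over the local ring of $S$ at $z$. Now fix $w,w'$, and consider the $(w,w')$ entries of the elements $\psi_{wyw'^{-1}}$, $y\in W_z$. Their coefficients form a triangular matrix for a suitable order on $W_z$. By (\ref{e:lead}), its diagonal entries agree up to units with the leading coefficients of the $\psi_y\in\cH_z(C_w,D_{w'})$. Comparing determinants shows that these entries form a basis. So the map is onto. Both sides are free of rank $|W|^2$ over $\cO$.
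\end{proof}

\subsection{Induced modules}\label{s:ind}
For an $\cH_z$-module $M$, let $\Ind M=\cH\otimes_{\cH_z}M$. Then
\begin{equation}\label{e:ind}
(\Ind M)_C=\bigoplus_{w\in W^z}\phi_w\otimes M_{C_w}.
\end{equation}
A grading of $M$, or an increasing filtration compatible with degrees, induces one on $\Ind M$. The summand for $w$ is shifted by $\deg\phi_w$.

Suppose that $M$ is finite dimensional and supported sufficiently near $z$. The matrices $(f^{w,w'})$ make $\bigoplus_{C,w}w\otimes M_{C_w}$ an $\cH$-module. The natural map to it from $\Ind M$ has matrix $(\phi_{w'}^{w,1})$. This is triangular with invertible diagonal, so the map is an isomorphism. If $M$ has a form, define
\begin{equation}\label{e:indform}
\Big\langle\sum_ww\otimes y_w,\sum_ww\otimes y'_w\Big\rangle=\sum_w\Big\langle\frac{w^{-1}(\mu_C)}{\mu^z_{C_w}}\,y_w,\,y'_w\Big\rangle ,
\end{equation}
where $\mu^z$ refers to $\cH_z$. It is invariant by the definition of $\bullet$. In the coordinates (\ref{e:ind}) it reads $\langle G\,\cdot,\cdot\rangle$, for an invertible matrix $G$ over $\cO\otimes\cH_z$ which does not depend on $M$. The same formula shows that $\Ind$ commutes with hermitian duals. Induced filtrations and forms are compatible with induction in stages.

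Translation by $tz$ is an automorphism of $\cH_z$. Twisting a simple $\cH_z$-module $\sigma$ by it gives a graded module $\sigma[t]$, with $\deg t=1$, whose fiber at $t$ is supported at $tz$. Put
$$Y(z,\sigma)=\Ind\sigma[t].$$
This is graded and free over $\bC[t]$. For $t>0$, its fiber $Y_t(z,\sigma)$ is filtered by the images $F_p$ of the elements of degree at most $p$.

If $\sigma$ has a form, (\ref{e:indform}) is a homogeneous form on $Y(z,\sigma)$ with values in $\bC[t^{\pm1}]$. It pairs the degrees $p,p'$ of $Y_C$ into $\bC t^{p+p'+m_C-d(\sigma)}$. If $L$ also has a form, it follows that
\begin{equation}\label{e:homog}
(y,y')_L\in\bC\,t^{\deg y+\deg y'+d(L)-d(\sigma)}\qquad(y,y'\in e_LY(z,\sigma)\text{ homogeneous}).
\end{equation}

\subsection{Graded affine Hecke algebras}\label{s:hecke}
Fix a $W$-invariant function $k:R\to\bR_{>0}$. Let $\hbar$ be the second coordinate on $E\oplus\bR$, and set
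$$\wti\cH=\cH\big(E\oplus\bR,\ W,\ \Psi\sqcup\{k_\al\hbar-\al:\al\in R\}\big).$$
For a chamber $C$ of $\cH$, the set $C\times\{0\}$ lies in a chamber $\wti C$ of $\wti\cH$. Put $\bH_\hbar=\bigoplus_{C,D}\wti\cH(\wti C,\wti D)$ and $\bH=\bH_\hbar/(\hbar-1)$. We write $M_C$ for $M_{\wti C}$.

If $\al^\perp$ is a wall of $C$, then $\wti\cH(\wti C,\wti C)$ contains $t_\al=s_\al+k_\al\hbar\partial_\al=1+(k_\al\hbar-\al)\partial_\al$. A direct calculation gives
\begin{equation}\label{e:t}
t_\al^2=1,\qquad t_\al^\bullet=t_\al,\qquad t_\al\al t_\al=-\al+2k_\al\hbar\,t_\al .
\end{equation}
In the proof of Lemma \ref{l:basis} we may use segments in $E$, with $t_\al$ in place of $\partial_\al$. Hence $\bH_\hbar$ is generated by polynomials, the crossings (\ref{e:cross}), and the $t_\al$.

For $\Psi=\emptyset$, the pair $(\bH,\bullet)$ is the graded affine Hecke algebra with the star operation of \cite[\S2]{BC}. Nonzero real parameters reduce to positive ones by changing the signs of some $t_\al$. We allow any $\Psi$ until section \ref{s:jantzen}.

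Let $s\in E$ be dominant. In the coordinates $(x-\hbar s,\hbar)$ we have $\wti\cH_{(s,1)}=\cR_s[\hbar]$, where
$$\cR_s=\cH\big(E,\ W_s,\ \Psi_s\sqcup\{-\al:\al(s)=k_\al\}\big).$$
Note that $\cR_0=\cH$. Let $M$ be an $\cR_s$-module supported near $0$. Let $\hbar$ act by $1$, induce to $\wti\cH$, and keep the chambers $\wti C$. This gives an $\bH$-module $I_s(M)=\bigoplus_{C,w}\phi_w\otimes M_{C_w}$.

The algebra $\cB=\bigoplus\cR_s(C_w,D_{w'})$ acts on $I_s(M)$ by matrices. By Lemma \ref{l:loc} and section \ref{s:ind}, there is an isomorphism
\begin{equation}\label{e:HB}
\cO\otimes\bH\cong\cO\otimes\cB
\end{equation}
which matches the two actions for every $M$. Each chamber of $\cR_s$ is some $C_w$, so $\cB$ is Morita equivalent to $\cR_s$. Thus the $I_s(L)$ are exactly the simple $\bH$-modules with central character $s$. Finally, let $\zeta$ be dominant for $W_s$. For small $t>0$ we have $\cR_{s+t\zeta}=(\cR_s)_\zeta$ and
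\begin{equation}\label{e:stages}
I_s(Y_t(\zeta,\sigma))=I_{s+t\zeta}(\sigma),
\end{equation}
compatibly with filtrations and forms.

\section{Polarized modules}\label{s:pol}

This section contains the analysis. Its main result is the estimate in Proposition \ref{p:estimate}, from which we deduce compactness and semisimplicity.

\subsection{Polarizations}
Let $V$ be a finite dimensional space with a nondegenerate hermitian form and an increasing filtration $F$. Call it \emph{polarized} if the form is nondegenerate on every $F_p$, and definite of sign $(-1)^p$ on $V_p=F_p\cap F_{p-1}^\perp$. Changing the sign on the odd $V_p$ gives the positive definite \emph{Hodge metric}. We write $*$ for its adjoint and $\|\cdot\|$ for its Hilbert--Schmidt norm. Let $N$ act on $V_p$ by $p$, and let $P_p$ be the orthogonal projection on $F_p$.

Let $x$ be self-adjoint for the form, with $xF_p\subset F_{p+1}$. Then $x=a+x^0-a^*$, where $a$ has degree $1$, and $x^0=(x^0)^*$ has degree $0$. If $F_n=V$, then
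\begin{equation}\label{e:taylor}
\sum_{p\le n}\log\det(P_pe^{-tx}|_{F_p})=t\tr\big((N-n-1)x\big)-\frac{t^2}2\|a\|^2+O(t^3).
\end{equation}
Indeed, $\sum_{p\le n}P_p=n+1-N$, and the second derivative of the $p$-th term is $\tr(P_px(1-P_p)xP_p)=-\|a|_{V_p}\|^2$.

\begin{lemma}\label{l:tensor}
If a tensor product of two nonzero filtered hermitian spaces is polarized, then so are both factors, possibly after negating both forms.
\end{lemma}

\begin{proof}
Put $\bar F^p=F_{p-1}^\perp$. The form is nondegenerate on all $F_p$ exactly when $\gr^F_p\gr_{\bar F}^q=0$ for $p\ne q$. These bigraded spaces are multiplicative under tensor products, so $p-q$ is constant on each factor. The constant is $0$ because $\dim\gr^F_p=\dim\gr^p_{\bar F}$. Finally, $V_p\otimes V'_q$ is definite of sign $(-1)^{p+q}$ for all $p,q$.
\end{proof}

\begin{definition}
Let $M$ be a finite dimensional $\bH_\hbar$-module with real weights, on which $\hbar$ is a scalar in $[0,1]$. Suppose that it has a form, and a filtration compatible with degrees. We call $M$ \emph{polarized} if $(M_C,\langle e^{-\om}\cdot,\cdot\rangle,F)$ is polarized for every chamber $C$ and every $\om\in\overline C$. Here $\om\in E$ acts as a linear polynomial.
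\end{definition}

Fix $n$. We say that $M$ has \emph{size at most $n$} if $\dim M\le n$, $F_{-n}=0$, $F_n=M$, and the weights have norm at most $n$. The letter $K$ denotes constants which depend only on $n$ and $(E,W,\Psi,k)$.

\subsection{Gram determinants}
Choose a basis of each $F_pM_C$, and put
$$\tau_C(\om)=\prod_{p\le n}\det\big(\langle e^{-\om}\cdot,\cdot\rangle|_{F_pM_C}\big),\qquad f_C=\log|\tau_C| .$$
If $M$ is polarized, then (\ref{e:taylor}), applied at each $\om$, shows that $f_C$ is concave on $\overline C$.

We will sum over the walls of all chambers with the following weights. By the divergence theorem,
\begin{equation}\label{e:zC}
z_C:=\int_Cx\,e^{-|x|^2/2}dx=\sum_\Gamma\Big(\int_\Gamma e^{-|x|^2/2}\Big)\,n_{\Gamma,C},
\end{equation}
where $\Gamma$ runs over the facets of $C$ and $n_{\Gamma,C}$ is the inward unit normal. The vector $z_C$ lies in the open cone $C$. The coefficient of $n_{\Gamma,C}$ is positive and depends only on $\Gamma$.

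\begin{proposition}\label{p:estimate}
If $M$ is polarized of size at most $n$, then $|f_C(\om)-f_C(0)|\le K|\om|$ for all $\om\in\overline C$.
\end{proposition}

\begin{proof}
The function $\tau_C(t\om)$ is a sum of polynomials times exponentials $e^{ct}$, with $c$ real and $|c|\le K|\om|$. So $\lim_{t\to\infty}f_C(t\om)/t\ge-K|\om|$. By concavity,
\begin{equation}\label{e:lower}
df_C(0)(\om)\ge f_C(\om)-f_C(0)\ge-K|\om| .
\end{equation}
It remains to bound $df_C(0)$. By (\ref{e:taylor}), it differs by a bounded linear form from $\theta_C(x)=\tr(Nx|_{M_C})$, where $N$ is taken at $\om=0$.

At a wall $\al^\perp$, the self-adjoint involution $t_\al$ preserves $F$, so it commutes with $N$. By (\ref{e:t}), $\theta_C(\al)=k_\al\hbar\tr(Nt_\al)$, which is bounded.

At a wall $\beta^\perp$, the crossing $u$ preserves $F$, and its adjoint $u^\bullet$ raises $F$ by at most one. Hence $u=u_0+u_{-1}$ and $u^\bullet=u_0^*-u_{-1}^*$, where subscripts denote degrees. Since $uu^\bullet$ and $u^\bullet u$ both act by $-\beta$,
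\begin{equation}\label{e:jump}
\theta_{C_+}(\beta)+\theta_{C_-}(-\beta)=-\tr([N,u]u^\bullet)=-\|u_{-1}\|^2\le0 .
\end{equation}

Now (\ref{e:zC}) gives $\sum_Cdf_C(0)(z_C)\le K$. Each term is bounded below by (\ref{e:lower}), so each term is bounded. Apply (\ref{e:lower}) to $\om=z_C\pm\epsilon x$, for unit vectors $x$ and a small fixed $\epsilon$. This bounds $df_C(0)$.
\end{proof}

\subsection{Compactness}
A \emph{Hodge frame} of $M$ is a union of orthonormal bases of the spaces $(M_C)_p$ at $\om=0$. In such a frame, the form and the filtration depend only on the dimensions of these spaces.

\begin{proposition}\label{p:compact}
A sequence of polarized $\bH$-modules of size at most $n$ has a subsequence which converges, in Hodge frames, to a polarized $\bH$-module.
\end{proposition}

\begin{proof}
We may assume that the dimensions of the $(M_C)_p$ are constant. Let $x\in C$, and suppose that its norms $r_i$ on the spaces $M_C$ tend to infinity. Along a subsequence, $x/r_i$ tends to a nilpotent operator $y=a+y^0-a^*$ of norm $1$. By Proposition \ref{p:estimate}, $f_C(tx/r_i)-f_C(0)\to0$ for every $t\ge0$. So the left side of (\ref{e:taylor}) vanishes for $y$ and small $t\ge0$, which gives $a=0$. Then $y$ is hermitian and nilpotent, a contradiction.

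Since $C$ spans $E$, all linear polynomials have bounded norm. The $t_\al$ are unitary. For a crossing, (\ref{e:jump}) bounds $u_{-1}$, and $\|u_0\|^2-\|u_{-1}\|^2=-\tr\beta$ then bounds $u_0$. So a subsequence converges to a module. The limit is polarized at $\om=0$ and satisfies $|\tau_C(\om)|\ge e^{-K|\om|}|\tau_C(0)|$. By continuity in $\om$, it is polarized on all of $\overline C$.
\end{proof}

\subsection{Semisimplicity}

\begin{proposition}\label{p:ss}
A polarized module is semisimple.
\end{proposition}

\begin{proof}
Let $M'$ be a submodule, and let $\pi$ be the projection on $M'$ which is orthogonal for the Hodge metric at $\om=0$. We show that $\pi$ commutes with the generators. For any operator $y$ preserving the image of an orthogonal projection $\pi$,
\begin{equation}\label{e:comm}
\tr([y,y^*]\pi)=\|\pi y(1-\pi)\|^2 .
\end{equation}
Define a linear form on $E$ by $\varphi_C(x)=\tr([N,x]\pi|_{M_C})$.

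Fix $x\in C$. By Gram--Schmidt there are automorphisms $g_t$ of $(M_C,F)$, $t\ge0$, with $g_0=1$ and $\langle e^{-tx}g_t\cdot,g_t\cdot\rangle=\langle\cdot,\cdot\rangle$. Write $x_t=g_t^{-1}xg_t=a+x^0-a^*$ and $b=[N,x_t]=a+a^*$. Differentiating shows that $g_t^{-1}\dot g_t$ equals $\frac12x^0-a^*=\frac12(x_t-b)$, up to a skew-hermitian operator of degree $0$. We remove this operator by a unitary change of $g_t$. Let $\pi_t$ be the orthogonal projection on $g_t^{-1}M'_C$. Then
$$\dot x_t=\tfrac12[b,x_t],\qquad \dot b=\tfrac14[x_t,x_t^*],\qquad \dot\pi_t=\tfrac12\big((1-\pi_t)b\pi_t+\pi_tb(1-\pi_t)\big).$$
By (\ref{e:comm}),
$$\frac d{dt}\tr(b\pi_t)=\tfrac14\|\pi_tx_t(1-\pi_t)\|^2+\|(1-\pi_t)b\pi_t\|^2\ge0 .$$
The function $f_C(tx)$ has second derivative $-\|a\|^2$, and its first derivative is bounded below. So $\int_0^\infty\|a\|^2dt<\infty$, and $\tr(b\pi_t)$ increases to $0$. Thus $\varphi_C(x)\le0$, and equality implies that $\pi$ commutes with $x$ on $M_C$.

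At a wall $\al^\perp$, the unitary operator $t_\al$ commutes with $N$ and $\pi$. So $\varphi_C(\al)=0$ by (\ref{e:t}). At a wall $\beta^\perp$, put $u'=u^\bullet$. Then $[N,u]=\frac12(u'^*-u)$ and $[N,u']=\frac12(u'-u^*)$. Therefore
\begin{align*}
\varphi_{C_+}(\beta)+\varphi_{C_-}(-\beta)&=\tfrac12\tr\big(([u,u^*]+[u',u'^*])\pi\big)\\
&=\tfrac12\|\pi u(1-\pi)\|^2+\tfrac12\|\pi u'(1-\pi)\|^2 .
\end{align*}
By (\ref{e:zC}), $\sum_C\varphi_C(z_C)$ is a positive combination of these squares. But each $\varphi_C(z_C)\le0$. Hence $\pi$ commutes with all crossings, and $\varphi_C(z_C)=0$. A linear form which is nonpositive on the open cone $C$ and vanishes at a point of $C$ is zero. So $\pi$ also commutes with $S$.
\end{proof}

\section{Signatures and Hodge--Riemann relations}

We first show that generic principal series are polarized. Then we let the central character become singular.

\subsection{Generic principal series}
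Let $z=(\nu,\hbar)$ lie in a chamber $D$ of $\wti\cH$, with $0\le\hbar\le1$. Let $X(z)$ be the $\bH_\hbar$-module induced from evaluation at $z$. By (\ref{e:indform}), $X(z)_C$ is the space of functions on $W$, with the form
$$\langle e^{-\om}g,g'\rangle=\sum_{y\in W}e^{-(\om,y\nu)}\mu_{\wti C}(yz)\,g(y)\overline{g'(y)} .$$
The element $\psi_w=\sum f_yy\in\wti\cH(\wti C,D)$ gives the real function $g_w(y)=f_y(yz)$. Put $p(w)=\deg\psi_w$ and $B_p=\{w:p(w)\le p\}$. The $g_w$ with $w\in B_p$ form a basis of $F_p$. By (\ref{e:lead}), the sign of $\mu_{\wti C}(wz)$ is $(-1)^{p(w)}$.

\begin{theorem}\label{t:generic}
The module $X(z)$ is polarized.
\end{theorem}

\begin{proof}
Choose $\nu'$ in the same chamber of $\cH$ as $\nu$, such that the segment from $(\nu',0)$ to $z$ meets the hyperplanes $k_\al\hbar=\al$ one at a time. We now let $z$ vary on this segment.

\emph{Step 1: normalized determinants.} The matrix
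$$A_{w,y}=\frac{g_w(y)\,|\mu_{\wti C}(yz)|^{1/2}}{g_w(w)\,|\mu_{\wti C}(wz)|^{1/2}}$$
is unitriangular for the Bruhat order. Put $\lambda_B=\sum_{y\in B}y\nu$ and $\epsilon_B=\prod_{y\in B}(-1)^{p(y)}$. By the Cauchy--Binet formula, the Gram determinant of $F_p$ is a nonzero constant times $e^{-(\om,\lambda_{B_p})}$ times
\begin{equation}\label{e:CB}
\hat\tau_p(z,\om)=\sum_{|B|=|B_p|}\epsilon_B\epsilon_{B_p}\det(A_{B_p,B})^2\,e^{-(\om,\lambda_B-\lambda_{B_p})} .
\end{equation}
Put $\hat\tau_C=\prod_{p\in\bZ}\hat\tau_p$. Almost all factors are $1$.

The term $B=B_p$ in (\ref{e:CB}) is $1$. For any other nonzero term, there is a bijection $B_p\to B$ which lowers or fixes each element in the Bruhat order. So $\lambda_B-\lambda_{B_p}$ is a nonzero combination of simple roots. Each coefficient is a linear function of $\nu$ which is either zero or positive on the open dominant cone. It follows that the exponentials in (\ref{e:CB}) are continuous in $z$, uniformly for $\om\in\overline C$. It also follows that $\hat\tau_p\to1$ along rays in $C$. In particular, $\hat\tau_p$ does not depend on the choice of the $\psi_w$.

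Along such a ray, the suitably rescaled Gram matrix of the $g_w$ tends to $\operatorname{diag}((-1)^{p(w)})$. Hence $X(z)$ is polarized if and only if $\hat\tau_C>0$ on $\overline C$ for every $C$. Put
$$\eta(z)=\min_C\ \inf_{\om\in\overline C}\hat\tau_C(z,\om).$$
This function is continuous away from the walls.

\emph{Step 2: $\eta$ extends continuously across the walls.} Let the segment cross the wall $\gamma^\perp$, $\gamma=k_\al\hbar-\al$, at $z_0$. Let $D_\pm$ be the two chambers, with $\gamma(D_+)>0$. Split $W=W_+\sqcup W_-$ according to the sign of $w\gamma$ on $\wti C$.

For $w\in W_+$, an element $\psi_w$ for $D_+$ also serves for $D_-$. For $w\in W_-$, if $\psi_w$ is chosen for $D_-$, then $\psi_w\gamma$ serves for $D_+$, and the factor $\gamma$ does not affect $A$. So we can compute $A$ on both sides from these same elements $\psi_w$, for which $g_w(w)\ne0$ at $z_0$.

The function $\mu_{\wti C}(yz)$ has a simple pole at $z_0$ if $y\in W_-$, and is a unit otherwise. If $w\in W_+$ and $y\in W_-$, then $g_w(y)$ vanishes at $z_0$, by the definition of $\wti\cH(\wti C,D_+)$. Thus both off-diagonal blocks of $A$ are $O(|\gamma(z)|^{1/2})$. So $A$ is continuous at $z_0$, and block diagonal there.

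The limit of $\hat\tau_p$ from either side is therefore a product of two factors, one for each block. On crossing the wall, $p(w)$ is unchanged on $W_+$ and shifts by $1$ on $W_-$. This only reindexes the factors for $W_-$. The product over all $p$ thus has the same limit from both sides, uniformly in $\om$.

\emph{Step 3: a gap.} There is $c>0$ such that $\eta(z)>0$ implies $\eta(z)\ge c$, for $z$ off the walls. Indeed, the coefficients in (\ref{e:CB}) are bounded on the segment. So we can fix $\om_C\in C$ with $\hat\tau_C(z,\om_C)\ge\frac12$ for all $z$. If $\eta(z)>0$, then $X(z)$ is polarized, of bounded size. The function $\log\hat\tau_C$ is concave and tends to $0$ along rays in $C$, so it is nondecreasing along them. By Proposition \ref{p:estimate},
$$\hat\tau_C(z,\om)\ge\hat\tau_C(z,0)\ge\tfrac12e^{-K|\om_C|}\qquad(\om\in\overline C).$$

\emph{Step 4.} At $(\nu',0)$ we may take the $\psi_w$ to be products of crossings and elements $t_\al$. Since $t_\al=s_\al$ when $\hbar=0$, we get $A=1$ and $\eta=1$. By Steps 2 and 3, $\eta\ge c$ on the whole segment.
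\end{proof}

\subsection{Singular central character}
Fix a dominant $s$. We use the notation of sections \ref{s:star} and \ref{s:ind} for the algebra $\cR_s$.

\begin{proposition}\label{p:limit}
Let $Y=Y(\zeta,\sigma)$, where $\sigma$ has a form. Assume that $X_t=I_s(Y_t)$ is polarized for a sequence of values $t\to0^+$.
\begin{enumerate}
\item Every simple $L$ with $e_LY\ne0$ has a form for which $I_s(L)$ is polarized.
\item For this form, $(e_LY_t,(~,~)_L,F)$ is polarized for all $t>0$.
\item If a homogeneous $r\in e_{L'}Je_L$ is nonzero on $Y$, then $2\deg r+d(L')-d(L)>0$.
\end{enumerate}
\end{proposition}

\begin{proof}
By Propositions \ref{p:compact} and \ref{p:ss}, a subsequence of the $X_t$ converges in Hodge frames to a polarized semisimple $\bH$-module $\overline X$. Each element of $\cO$ acts on $X_t$, for small $t$, by a scalar which converges. By (\ref{e:HB}), each element of $\cO\otimes\cB$ therefore converges as well. The algebras $\cB$ and $\bH$ have the same image in $\End\overline X$. Hence matrices with entries in $J$ act on $\overline X$ by zero.

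By (\ref{e:isotypic}), $X_t=\bigoplus_LI_s(L)\otimes e_LY_t$ as filtered spaces. This decomposition is given by homogeneous matrix units in $\cB$, graded with the shifts $\deg\phi_w$. They converge, and they still shift $F$ by their degrees in the limit. So the isotypic decomposition
$$\overline X=\bigoplus_LI_s(L)\otimes U_L$$
is a direct sum of tensor products of filtered spaces, and the filtered space $U_L$ is the limit of the $e_LY_t$.

The form pairs each isotypic component $Z$ with one component $Z'$. The orthogonal summand $Z+Z'$ is polarized, and its lowest filtration step is a definite space which meets $Z$ or $Z'$. If $Z\ne Z'$, both are isotropic, which is impossible. So $I_s(L)$ has a form. By section \ref{s:ind}, it is induced from a form on $L$. The form on $I_s(L)\otimes U_L$ is a tensor product. By Lemma \ref{l:tensor}, we can choose the sign on $L$ so that $I_s(L)$ and $U_L$ are both polarized. This proves (1).

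Regard $e_LY_t$ as a subspace of one summand $\phi_w\otimes(Y_t)_{C_w}$ of $X_t$, and $\kappa_L$ as the corresponding element of $\cB$. Then $(y,y')_L=\langle G^{-1}\kappa_Ly,y'\rangle_{X_t}$. The operator $G^{-1}\kappa_L$ converges, and in the limit it acts on the factors $I_s(L)$ only. Moreover $\langle G^{-1}\kappa_L\ell_L,\ell_L\rangle_{I_s(L)}=1$. Hence $(~,~)_L$ converges to the form of $U_L$. Being polarized is an open condition, so (2) holds for some $t>0$. By (\ref{e:homog}) it holds for all $t>0$.

An orthonormal basis of the spaces $(e_LY_1)_p$ lifts to a homogeneous $\bC[t]$-basis $y_i$ of $e_LY$. By (\ref{e:homog}),
\begin{equation}\label{e:HR}
(y_i,y_j)_L=\delta_{ij}\,(-1)^{\deg y_i}\,t^{\,2\deg y_i+d(L)-d(\sigma)} .
\end{equation}
These bases show that the norm of $r:e_LY_t\to e_{L'}Y_t$, for the Hodge metrics of (2), is a constant times $t^{\deg r+(d(L')-d(L))/2}$. Those metrics converge to the Hodge metrics of $U_L$ and $U_{L'}$, and $r$ converges to $0$. This proves (3).
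\end{proof}

\begin{theorem}\label{t:HR}
The following hold for every algebra $\cR_s$, and in particular for $\cH=\cR_0$.
\begin{enumerate}
\item Every simple module $L$ has a form for which $I_s(L)$ is polarized. We fix these forms.
\item \emph{(Purity.)} Every nonzero homogeneous $r\in e_{L'}Je_L$ satisfies $2\deg r+d(L')>d(L)$.
\item \emph{(Hodge--Riemann relations.)} For every $(\zeta,\sigma)$, the module $\sigma$ has a form such that each $e_LY(\zeta,\sigma)$ has a homogeneous $\bC[t]$-basis satisfying (\ref{e:HR}).
\end{enumerate}
\end{theorem}

\begin{proof}
Let $\zeta$ lie in a chamber of $\cR_s$, so that $\sigma=\bC$. The hypothesis of Proposition \ref{p:limit} holds by (\ref{e:stages}) and Theorem \ref{t:generic}. No nonzero element of $\cR_s$ kills all these modules, since their matrix coefficients are the values $f_w(w\zeta)$. This gives (1) and (2).

For general $(\zeta,\sigma)$, apply (1) at the points $s+t\zeta$. One of the two signs of the form on $\sigma$ polarizes (\ref{e:stages}) for a sequence $t\to0^+$. Proposition \ref{p:limit} then gives (3).
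\end{proof}

Say that $L$, with its degrees raised by $p$, has \emph{center} $2p+d(L)$. Purity says that in a finitely generated graded module with simple head, all other composition factors have strictly larger center than the head.

\section{Langlands classification and irreducible characters}

We now turn purity into an algorithm, and apply it to affine Hecke algebras.

\subsection{Langlands quotients}
The \emph{character} $[L]$ of a simple $\cH$-module is the function on chambers given by $[L](C)=\sum_j\dim(L_C\text{ in level }d(L)+j)\,v^j$. It is invariant under the bar involution $v\mapsto v^{-1}$. For $\Delta(z,\sigma)=Y_0(z,\sigma)$, formula (\ref{e:ind}) gives the character by levels, up to a power of $v$, as
\begin{equation}\label{e:char}
[\Delta(z,\sigma)](C)=\sum_{w\in W^z}v^{\#\{\beta\in\Psi:\ \beta(wz)\beta(C)<0\}-2\ell(w)}\,[\sigma](C_w).
\end{equation}

Let $\Supp M$ be the union of the $\overline C$ with $M_C\ne0$. Fix a $W$-invariant $\chi\in E$. Call $L$ \emph{$\chi$-tempered} if $(\chi,x)\le0$ on $\Supp L$. A \emph{Langlands pair} $(z,\sigma)$ consists of a dominant $z$ and a $(\chi-z)$-tempered simple $\cH_z$-module $\sigma$.

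The set $\Supp\sigma$ is stable under translation by the intersection of all the hyperplanes $\al^\perp,\beta^\perp$ through $z$. So $z$ is the orthogonal projection of $\chi$ on that intersection. In particular there are finitely many $z$, and $(\chi-z,z)=0$.

\begin{proposition}\label{p:langlands}
For a Langlands pair, $\Delta(z,\sigma)$ has a simple head $L=L(z,\sigma)$. This is a bijection from Langlands pairs to simple modules. Moreover,
\begin{equation}\label{e:c}
[\Delta(z,\sigma)]=[L]+\sum_{L'=L(z',\sigma'),\ |z'|<|z|}c_{L,L'}(v)\,[L'],\qquad c_{L,L'}(v)\in v\bN[v].
\end{equation}
\end{proposition}

\begin{proof}
If $\sigma_{C_w}\ne0$ and $x\in\overline C$, then $(\chi-z,w^{-1}x-z)\le0$. Therefore
$$|x-\chi|^2=|w^{-1}x-\chi|^2\ge|z-\chi|^2+|w^{-1}x-z|^2 .$$
So $z$ is the unique point of $\Supp\Delta(z,\sigma)$ nearest to $\chi$. Taking $x=z$ shows that, on the chambers adjacent to $z$, the module $\Delta(z,\sigma)$ is just $\sigma$. Since $\sigma$ generates, there is a unique maximal submodule, and it vanishes on these chambers. The quotient $L$ determines $z$ and $\sigma$.

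Conversely, given $L$, let $z$ be a point of $\Supp L$ nearest to $\chi$. Let $\sigma$ be a simple $\cH_z$-submodule of $L$. For $x\in\Supp\sigma$ and small $\epsilon>0$ we have $z+\epsilon x\in\Supp L$, so $(\chi-z,x)\le0$. Thus $(z,\sigma)$ is a Langlands pair, and $\Delta(z,\sigma)$ maps onto $L$.

The other factors of $\Delta(z,\sigma)$ have supports farther from $\chi$. Since $|z-\chi|^2=|\chi|^2-|z|^2$, they have $|z'|<|z|$. On the chambers adjacent to $z$, (\ref{e:char}) is bar invariant, so the head contributes $[L]$ without a shift. Purity now gives (\ref{e:c}).
\end{proof}

We set $c_{L,L}=1$, and $c_{L,L'}=0$ for the remaining pairs.

\subsection{The algorithm}\label{s:alg}
Assume that $\Psi$ lies in an open half-space. If $\Psi=\emptyset$, the only simple module is the coinvariant algebra of $W$. Otherwise put $\chi=\sum_{\beta\in\Psi}\beta\ne0$. A Langlands pair for $\pm\chi$ with $z\ne0$ has $(\pm\chi,z)=|z|^2>0$, hence $\Psi_z\subsetneq\Psi$. This allows induction on $|\Psi|$.

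Let $\cK$ be the $\bQ(v)$-span of the $[L]$. Let $\cT_\pm\subset\cK$ consist of the functions which vanish on every chamber meeting $\{x:(\pm\chi,x)>0\}$. Clearly $\cT_+\cap\cT_-=0$. The first part of the next lemma adapts the arguments of \cite{EM} and \cite[\S4.4]{BC}.

\begin{lemma}\label{l:span}\
\begin{enumerate}
\item The $[L]$ are linearly independent, and the $\pm\chi$-tempered ones span $\cT_\pm$.
\item The space $\cK$ is spanned by the functions $C\mapsto\sum_wv^{n(C,wD)-2\ell(w)}$, one for each chamber $D$. Here $n(C,wD)$ is the number of $\beta\in\Psi$ which separate $C$ from $wD$.
\end{enumerate}
\end{lemma}

\begin{proof}
In a linear combination of the $[L]$, choose a term $L(z,\sigma)$ with $|z|$ maximal, and suppose that $z\ne0$. Only terms with the same $z$ have $z$ in their support. So on the chambers adjacent to $z$, the combination is a nontrivial combination of the $[\sigma]$, which is nonzero by induction. Hence a combination lying in $\cT_+$ involves only $\chi$-tempered modules. The same holds for $-\chi$. No module is tempered for both, and (1) follows.

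By Lemma \ref{l:basis}, the function in (2) is $(1-v^2)^{\dim E}$ times the dimension of $\cH(C,D)$ graded by level. By (\ref{e:isotypic}), applied on both sides, this dimension is $\sum_{L,L'}[L'](C)\,\Gamma_{L',L}\,[L](D)$. Here $\Gamma_{L',L}$ is the dimension of $e_{L'}\cH e_L$ graded by $2\deg r+d(L')-d(L)$. By purity, $\Gamma$ is congruent to the identity modulo $v\bZ[[v]]$. So (2) follows from (1).
\end{proof}

\begin{theorem}\label{t:alg}
The following procedure lists the simple $\cH$-modules and computes their characters.
\begin{enumerate}
\item Compute $\cK$ and $\cT_\pm$ by Lemma \ref{l:span}(2). By induction and (\ref{e:char}), compute $[\Delta(z,\sigma)]$ for the Langlands pairs for $\pm\chi$ with $z\ne0$.
\item The characters so obtained for $-\chi$ form a basis of $\cK/\cT_-$. For each such $[\Delta]$, find the unique bar invariant element of $[\Delta]+\sum v\bZ[v][\Delta']$ in $\cK/\cT_-$.
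\item Keep those of these elements which lie in the image of $\cT_+$. Their unique preimages in $\cT_+$ are the $\chi$-tempered characters.
\item All $[\Delta(z,\sigma)]$ for $\chi$ are now known. The character $[L(z,\sigma)]$ is the unique bar invariant element of $[\Delta(z,\sigma)]+\sum v\bZ[v][\Delta']$ in $\cK$.
\end{enumerate}
\end{theorem}

\begin{proof}
Inverting (\ref{e:c}) shows that the $[L]$ satisfy the conditions in (2) and (4). They are the only solutions, since a bar invariant element of $\sum v\bZ[v][L']$ is zero. The bar involution is unitriangular on the $[\Delta]$, so the solutions are found by the usual Kazhdan--Lusztig recursion. Step (3) is correct by Lemma \ref{l:span}(1).
\end{proof}

The characters determine the polynomials (\ref{e:c}) for every choice of $\chi$.

\subsection{Affine Hecke algebras}
Let $R$ be crystallographic, and let $T$ be the complex torus whose character group is the weight lattice. Let $q:R\to\bC^\times$ be $W$-invariant. In its faithful polynomial representation, the affine Hecke algebra $H$ is generated by $\bC[T]$ and the operators
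$$T_\al+1=c_\al(1-s_\al)\quad(\al\text{ simple}),\qquad c_\al=\frac{1-q_\al e^\al}{1-e^\al}.$$
Fix $\xi\in T$. By \cite{St}, its stabilizer $W_\xi$ is the reflection group of $R_\xi=\{\gamma:e^\gamma(\xi)=1\}$. Put
$$\cH=\cH\big(E\oplus\bR,\ W_\xi,\ \{\hbar-\gamma:\ \gamma\in R,\ q_\gamma e^\gamma(\xi)=1\}\big).$$
Theorem \ref{t:alg} applies to this algebra. Let $W^\xi=\{w:w(R_\xi\cap R^+)\subset R^+\}$. For $w\in W^\xi$, let $D_w$ be the chamber containing $(w^{-1}\rho,0)$, where $\rho$ is strictly dominant for $R$. The next statement completes the proof of Theorem \ref{t:B}.

\begin{proposition}
The simple $H$-modules with central character $W\xi$ correspond bijectively to the simple $\cH$-modules $L$ with $\bigoplus_wL_{D_w}\ne0$. The weight $w\xi$ has multiplicity $[L](D_w)|_{v=1}$.
\end{proposition}

\begin{proof}
Complete $H$ at $W\xi$. Identify the completion of $\bC[T]$ at $w\xi$ with power series on $E$, by means of $w$ and the exponential map at $\xi$. Then $\widehat H$ is an algebra of matrices indexed by $W^\xi$, and it contains all diagonal matrices of power series. We claim that it is the completion of $\bigoplus_{w,w'}\cH(D_w,D_{w'})/(\hbar)$. The latter acts faithfully on the same space, because the coefficients (\ref{e:lead}) are nonzero modulo $\hbar$.

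Let $\al$ be simple and $\gamma=w^{-1}\al$. If $\gamma\notin R_\xi$, the row $w$ of $T_\al+1$ has the entries $\pm c_\gamma$ in the columns $w$ and $s_\al w$. If $\gamma\in R_\xi$, it has the single entry $c_\gamma(1-s_\gamma)$. Up to units these entries are $1$ and $\partial_\gamma$ respectively, multiplied by $\gamma$ exactly when $q_\gamma e^\gamma(\xi)=1$. They lie in $\cH/(\hbar)$, which gives one inclusion.

For $y\in W_\xi$, multiply the $T_\al+1$ along a reduced word for $wyw'^{-1}$. In the $(w,w')$ entry, the coefficient of $y$ is $\pm\prod c_\gamma$, over the roots with $\gamma(w^{-1}\rho)>0>\gamma(yw'^{-1}\rho)$. Up to a unit, this is (\ref{e:lead}) modulo $\hbar$. The determinant argument of Lemma \ref{l:loc} gives the other inclusion.

Finally, the simple modules of an idempotent truncation of $\cH$ are the nonzero truncations of the simple $\cH$-modules, and $\hbar$ acts on these by zero.
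\end{proof}

\section{Jantzen filtration and hermitian Kazhdan--Lusztig polynomials}\label{s:jantzen}

In this section $\Psi=\emptyset$, so $\bH$ is the graded affine Hecke algebra. The vectors $\{-\al:\al(s)=k_\al\}$ which define $\cR_s$ are negative on $s$, so Theorem \ref{t:alg} applies to $\cR_s$. If $C$ is the dominant cone, the weight $ws$ has multiplicity $[L](C_w)|_{v=1}$ in $I_s(L)$. Hence $I_s(L)$ satisfies Casselman's criterion for temperedness exactly when $L$ is $s$-tempered. We define $c_{L,L'}(v)$ by (\ref{e:c}) with $\chi=s$.

\subsection{Standard modules}
Let $X(M,\sigma,\nu)=\bH\otimes_{\bH_M}(\sigma\otimes\bC_\nu)$ be a standard module with real central character, as in \cite{Ev} and \cite[\S4.1]{BC}. A \emph{dominant direction} is a vector $\zeta$ which vanishes on $R_M$ and is positive on $R^+\setminus R_M$.

Let $s$ be the $M$-dominant representative of the central character of $\sigma\otimes\bC_\nu$. It need not be dominant. However, there is an element of $W$ which makes $s$ dominant and keeps the positive roots orthogonal to $s$ positive. Transporting by it, we may use $\cR_s$ and $I_s$ at the point $s$ itself. Then $(\cR_s)_\zeta$ is the algebra attached to $\bH_M$ and $s$. So $\sigma\otimes\bC_\nu$ corresponds to a simple $(\cR_s)_\zeta$-module $\sigma'$, which is $(s-\nu)$-tempered.

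\begin{lemma}\label{l:standard}
Over the local ring $\bC[t]_{(t)}$, we have $X(M,\sigma,\nu+t\zeta)\cong I_s(Y(\zeta,\sigma'))$.
\end{lemma}

\begin{proof}
For $w\in W_M\cap W^s$, the chamber $C_w$ is adjacent to $\zeta$. For $f\in\bH_M$ and $w'\in W_M\cap W^s$, the entries $f^{w,w'}$ are the same for $\bH_M$ and for $\bH$. Therefore $\bigoplus_{w\in W_M\cap W^s}w\otimes\sigma'[t]_{C_w}$ is an $\bH_M$-submodule of the right side, isomorphic to $\sigma\otimes\bC_{\nu+t\zeta}$. It generates the right side, by (\ref{e:HB}). We obtain a surjection between free modules of the same rank $[W:W_M]\dim\sigma$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:A}]
By (\ref{e:stages}), the family in Lemma \ref{l:standard} is irreducible for small $t>0$, so its form is unique up to a scalar. The functor $I_s$ is an equivalence, and it changes forms by the invertible matrix $G$. It thus suffices to study the Jantzen filtration of $Y=Y(\zeta,\sigma')$. Its special fiber is $\Delta(\nu,\sigma')$, and $(\nu,\sigma')$ is a Langlands pair for $\chi=s$, with head $L$.

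The Jantzen filtration is a filtration by graded submodules. Since $\kappa_{L'}$ maps $e_{L'}Y$ onto $e_{L'}^\bullet Y$, applying $e_{L'}$ gives the Jantzen filtration of the form $(~,~)_{L'}$. This form is diagonalized in (\ref{e:HR}). The vector $y_i$ corresponds to a composition factor $L'$ with center $2\deg y_i+d(L')$. So, up to a common constant, the layer in which a factor lies is its center.

By purity, $J$ kills each layer, which proves (1). The layer $0$ is then the head $L$, and (\ref{e:c}) gives (2). Let $y_0$ be the basis vector for the head. A vector $y_i$ in the layer $n$ satisfies
$$n=2\deg y_i+d(L')-2\deg y_0-d(L).$$
Normalize the form to induce the chosen one on $L$. By (\ref{e:HR}), the sign of $y_i$ is then $(-1)^{\deg y_i-\deg y_0}$, which proves (3). The last assertion is Theorem \ref{t:alg}.
\end{proof}

\begin{remark}
For equal parameters, \cite{Ci} identifies the Jantzen multiplicities with the coefficients of Lusztig's polynomials $P_{L,L'}(q)$. Let $\cO_L$ be the orbit attached to $L$. Theorem \ref{t:A}(3) then reads
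$$P^h_{L,L'}(q)=\epsilon(L)\epsilon(L')P_{L,L'}(-q),$$
as predicted in \cite[Conjecture 6.3.2]{BC}. Here $\epsilon(L)$ is $(-1)^{\lfloor(\dim\cO_L-d(L))/2\rfloor}$ times the sign of our form on the lowest $W$-types.
\end{remark}

\subsection{Unitarity}
Let $\delta$ be the automorphism of $\bH$ defined by $-w_0$. Let $X$ be a simple module with real central character. By \cite[\S3.1]{BC}, it has a $\star$-invariant form exactly when $X^\delta\cong X$. In that case $\delta$ acts on $X$ by an involution, and the $\star$-form is $\langle\,\cdot\,,t_{w_0}\delta\,\cdot\,\rangle$.

\begin{corollary}\label{c:unitary}
Such a module is $\star$-unitary if and only if, up to one overall sign, $t_{w_0}\delta$ acts on $\gr^F_pX$ by $(-1)^p$ for all $p$.
\end{corollary}

\begin{proof}
The filtration of $X=I_s(L)$ is canonical up to shift, so $\delta$ preserves it. Also $\delta$ preserves the form up to sign, and the sign is $+$ because $X$ is polarized. Hence $t_{w_0}\delta$ is a self-adjoint involution which preserves each definite space $F_p\cap F_{p-1}^\perp$.
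\end{proof}

\subsection{A dihedral example}
Let $W=I_2(2m)$ with $m\ge3$, and let $s\ne0$ lie on a wall. Choose the two parameters so that exactly four roots satisfy $\al(s)=k_\al$. Then $\cR_s$ has five chambers, which we order from $s$ to $-s$. For $\chi=s$ there are three Langlands pairs with $z\ne0$. With $[2]=v+v^{-1}$, formula (\ref{e:char}) gives
$$[\Delta_0]=[2]\,(1,v,v^2,v^3,v^4),\quad[\Delta_1]=(0,1,v,v^2,v+v^3),\quad[\Delta_2]=(0,0,1,2v,1+v^2).$$
The characters for $-\chi$ are their mirror images. The algorithm produces five simple modules, of which the last two are tempered:
\begin{gather*}
[L_0]=([2],1,0,0,0),\qquad[L_1]=(0,1,0,0,0),\qquad[L_2]=(0,0,1,0,0),\\
[L_3]=(0,0,0,1,0),\qquad[L_4]=(0,0,0,1,[2]).
\end{gather*}
The polynomials $c_{L,L'}(v)$ are given by
\begin{align*}
[\Delta_0]&=[L_0]+v^2[L_1]+(v+v^3)[L_2]+v^2[L_3]+v^4[L_4],\\
[\Delta_1]&=[L_1]+v[L_2]+v^2[L_4],\\
[\Delta_2]&=[L_2]+v[L_3]+v[L_4].
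\end{align*}
By Theorem \ref{t:A}(3), the two copies of $L_2$ in $\Delta_0$ carry opposite signs. For $m=3$ this is the subregular central character of $G_2$, and the layers and these two signs agree with the direct calculation in \cite{BC}. For $m\ge4$ the root system is not crystallographic.

\end{document}
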